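\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,enumerate}
\def\RR{{\mathbb R}}
\def\HH{{\mathbb H}}
\def\SSphere{{\mathbb S}}
\def\tr{{\rm tr}\,}
\def\Div{{\rm div}\,}
\def\re{{\rm Re}\,}
\def\gf{g_{\rm flat}}
\def\gc{g_{\rm can}}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cL{{\mathcal L}}
\def\cW{{\mathcal W}}
\def\cc{{\sf c}}
\def\eps{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\def\bproof{\noindent{\bf Proof.\;}}
\def\eproof{\hfill$\square$\medskip}
\def\step#1{\medskip\noindent\underline{Step #1:}}

\begin{document}
\title{A sharp threshold for the solvability of the $\sigma_k$-Yamabe problem below half the dimension}
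\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fix $p=n-2k\ge1$ and let $n$ be large. We prove that the $\sigma_k$-Yamabe problem is solvable in every admissible conformal class on every closed $n$-manifold if and only if $p\le7$. For $p\ge8$ we construct smooth metrics on the sphere, close to the round one, which are not conformal to any metric of constant $\sigma_k$-curvature.
\end{abstract}

\section{Introduction}

Let $(M,g)$ be a closed connected smooth Riemannian manifold of dimension $n\ge3$, with Schouten tensor
\[
A_g=\frac1{n-2}\Big({\rm Ric}_g-\frac{R_g}{2(n-1)}\,g\Big).
\]
Write $\sigma_k(A_g)$ for the $k$-th elementary symmetric function of its eigenvalues, and $\Gamma_k=\{\sigma_1>0,\dots,\sigma_k>0\}$. We call $g$ admissible if $A_g\in\Gamma_k$ everywhere. The following question goes back to Viaclovsky \cite{V}.

\begin{problem}\label{Pb}
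Is every admissible metric conformal to an admissible metric with $\sigma_k$ constant?
\end{problem}

For $k=1$ this is the Yamabe problem. For $k\ge2$ the answer is known to be positive in the following cases (see also \cite{GWW}):
\begin{enumerate}[(i)]
\item $k=2$, by Chang, Gursky and Yang \cite{CGY}, Ge and Wang \cite{GeW}, and Sheng, Trudinger and Wang \cite{STW};
\item $g$ locally conformally flat, by Guan and Wang \cite{GW2} and Li and Li \cite{LL1,LL2};
\item $k\ge n/2$, by Gursky and Viaclovsky \cite{GV}, Trudinger and Wang \cite{TW}, and Li and Nguyen \cite{LN}.
\end{enumerate}
The proofs of (iii) use that admissible metrics have nonnegative Ricci curvature. When $3\le k<n/2$ this fails, and by Branson and Gover \cite{BG} the equation is not variational unless $g$ is locally conformally flat. We determine, in high dimensions, how far below $n/2$ the conclusion of (iii) extends. Our main result is the following.

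\begin{theorem}\label{Main}
For every integer $p\ge8$ there is $n_0(p)$ with the following property. If $n=2k+p\ge n_0(p)$, there are $C^\infty$ metrics $g_\eps$ on $\SSphere^n$, converging to the round metric in $C^{10}$ as $\eps\to0$, such that no $C^2$ metric conformal to $g_\eps$ has constant $\sigma_k$-curvature.
\end{theorem}

These metrics have positive definite Schouten tensor, so they are admissible. The number $8$ cannot be lowered.

\begin{theorem}\label{Pos}
There is $n_0$ such that Problem \ref{Pb} has a positive answer if $n\ge n_0$ and $1\le n-2k\le7$. In this case the solutions of $\sigma_k=1$ form a compact set, unless $(M,g)$ is conformally the round sphere.
\end{theorem}

\begin{corollary}
In every sufficiently large dimension, the largest $k$ for which Problem \ref{Pb} has a negative answer is $\lfloor n/2\rfloor-4$.
\end{corollary}

\begin{remark}
Theorem \ref{Pos} uses the positive mass theorem in all dimensions \cite{SY,Lo}. Theorem \ref{Main} does not. We do not estimate $n_0(p)$, and we make no claim when $n-2k$ is comparable to $n$.
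\end{remark}

Here is the idea of Theorem \ref{Main}. Near the round metric, a solution is modelled on a bubble, and bubbles are parametrized by $\HH^{n+1}$. The equation defines a vector field on this space, which to second order is the gradient of an energy. This energy must have critical points. Using Asimov's round handles \cite{As}, we arrange that they form an infinite family of circles going to infinity. The non-variational part of the equation then pushes the bubble along each circle, so that there is no equilibrium. On the first circles the push comes from a cubic term. On the remaining ones it comes from the region where the equation degenerates.

For a bubble of size $\lambda$ that region exerts a force of order $\lambda^{p}$. We keep the energy above this force, but below the interaction with any second bubble. To obtain a smooth metric we use polynomial profiles, as Brendle \cite{Br} did in his blow-up examples. Profiles of degree four, whose energy has order $\lambda^8$, suffice, and those of lower degree do not. This explains the threshold.

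The closest earlier constructions are those of Ambrosetti and Malchiodi \cite{AM}, Brendle \cite{Br}, and Deng, Lu and Wei \cite{DLW}. They concern variational equations, and give noncompactness rather than nonexistence. The degenerate limit equation was studied by Li and Nguyen \cite{LN2} and, for $k=2$, by Deng and Lu \cite{DL}. The proof of Theorem \ref{Pos} follows Schoen's scheme for the Yamabe equation, see \cite{KMS}. Chen and Wang \cite{CW} recently disproved the Chern--Yamabe conjecture, another non-variational problem, by a different method.

Section \ref{Prelim} contains preliminary lemmas, and Section \ref{Peak} describes a solution near its highest peak. Theorem \ref{Pos} is proved in Section \ref{SecPos}. We construct $g_\eps$ in Section \ref{Constr} and prove Theorem \ref{Main} in Section \ref{SecMain}. Four auxiliary constructions are given in the appendix.

\section{Preliminary}\label{Prelim}

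Throughout, $p=n-2k\ge1$ is fixed, $n$ is large, and
\[
\gamma=\frac pk<1,\qquad \mu=1+\gamma,\qquad\text{so that}\quad k(2+\gamma)=n.
\]
The constants in $\lesssim$ and $\asymp$ may depend on $n$, but not on the member of the sequence under discussion. We pass to subsequences freely.

Let $f=(\sigma_k/\binom nk)^{1/k}$. The Schouten endomorphism of $w^{-2}g$ is
\[
\cA_g[w]=w\nabla^2w-\tfrac12|\nabla w|^2g+w^2A_g ,
\]
and we normalize the equation as $f(\cA_g[w])=\frac12$, $\cA_g[w]\in\Gamma_k$. We write $T_j$ for the Newton tensors, and $A'$, $W'$ for the linearized Schouten and Weyl tensors. For $A\in\bar\Gamma_k$ and a unit vector $\nu$,
\begin{equation}\label{cone}
|A|\le\tr A,\qquad nf(A)\le\tr A,\qquad T^\nu\!\cdot A\ge0,
\end{equation}
where $T^\nu=\nu\otimes\nu+\frac{\mu}{n-1}(I-\nu\otimes\nu)$ is the normal to $\partial\Gamma_k$ at $(-\mu,1,\dots,1)$. A radial function with $\psi'=R^{-\mu}m(R)$ and $m>0$ has Hessian in $\Gamma_k$, on $\partial\Gamma_k$, or outside $\bar\Gamma_k$, according as $m'>0$, $m'=0$ or $m'<0$.

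We use three known results.
\begin{enumerate}[(K1)]
\item Local estimates \cite{GW1,LL1,Li}. On a ball $B_r$ whose rescaled metric is bounded in $C^4$, a solution satisfies $|\nabla^j\log w|\lesssim(r^{-1}+\sup_{B_r}w^{-1})^j$ on $B_{r/2}$, $j=1,2$.
\item The Liouville theorem \cite{LL1,LL2}. Every solution on $\RR^n$ is a round metric $e^{2\omega}\gf$, $e^\omega=2\lambda/(\lambda^2+|x-x_0|^2)$. We call it the bubble $(x_0,\lambda)$.
\item The small perturbation theorem \cite{Sa}, \cite[Theorem 1.7]{Fan}. Suppose a degenerate elliptic equation is smooth and uniformly elliptic near the jets of a smooth function, which solves it up to a small $C^\alpha$ error. Then a viscosity solution which is $C^0$-close to that function is $C^{2,\alpha}$-close to it in the interior.
\end{enumerate}
We apply (K3) to $\sigma_k(W)=b$, $W\in\bar\Gamma_k$, written as $\sup\{t:W-tI\in\bar\Gamma_k,\ \sigma_k(W-tI)\ge b\}=0$, near matrices with $T_{k-1}>0$.

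The first lemma adapts the gradient estimate for Hessian equations \cite{ChW}. For $k=2$ compare \cite{DL}.

\begin{lemma}\label{grad}
Let $g$ be bounded in $C^3(B_1)$, and let $w$ be an admissible solution of $f(\cA_g[w])=b$, a constant. If $|w-1|+b+|A_g|+|\nabla A_g|\le\omega$ with $\omega$ small, then $|\nabla w|\lesssim\omega$ on $B_{1/2}$.
\end{lemma}

\bproof Put $w=1+\omega\psi$, $W=\cA_g[w]/(\omega w)$, $F^{ij}=\partial f/\partial W_{ij}$ and $\cF=\sum F^{ii}\ge1$. Let $\zeta$ be a cutoff and $\varphi=-\frac13\log(2-\psi)$. Consider a maximum point of $\log|\nabla\psi|+2\log\zeta+\varphi(\psi)$ at which $\zeta|\nabla\psi|$ is large, and take $e_1$ along $\nabla\psi$. Then $\psi_{1i}=-\psi_1(\varphi'\psi_i+2\zeta_i/\zeta)$. So $W_{11}<0$, which gives $F^{11}\ge\cF/n$. By the equation and its derivative, $F^{ij}\psi_{ij}$ and $F^{ij}\psi_{1ij}/\psi_1$ are $O(1+\omega\psi_1^2)\cF$. The second derivative test gives
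\[
0\ge(\varphi''-2\varphi'^2)F^{11}\psi_1^2-C(\zeta^{-2}+\omega\psi_1^2)\cF.
\]
Since $\varphi''=3\varphi'^2$, this bounds $\zeta\psi_1$.\eproof

Next let $h$ be a small symmetric tensor on an annulus in $\RR^n$. The average of $h$ over rotations is conformally trivial. Hence the average of $A'(h)$ is $D^2\chi$ for a radial function $\chi$, and $|\chi'(R)|$ is controlled by the mean of $|\partial h|+|h|/R$ on the sphere of radius $R$. Let $\bar w(R)$ be the spherical mean of $w$, and put
\[
{\sf y}(R)=R^\mu(\bar w+\chi)'(R).
\]

\begin{lemma}\label{mean}
Let $w^{-2}(\gf+h)$ be admissible on $\{R/2\le|Y|\le4R\}$. Suppose that there $|w-1|\le\omega\le1$ and $|h|\le H$, and that the means of $R^2|\partial^2h|$ and $R^2|\partial h|^2$ are at most $H$ and $H^2$. Then
\[
{\sf y}(R')\ge{\sf y}(R)-CR^\gamma H(\omega+H)\qquad\text{for }R\le R'\le2R.
\]
\end{lemma}

\bproof Let $W=\cA[w]/w$ and $\nu=Y/|Y|$. By \eqref{cone}, $T^\nu\cdot W\ge-C|h|\tr W$. The term $-|\nabla w|^2/2w$ in $W$ absorbs the Christoffel terms, so
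\begin{equation}\label{ptw}
T^\nu\cdot(D^2w+A'(h))\ge-C\big(|h|\tr W+|\partial h|^2+(|h|+|w-1|)|\partial^2h|\big).
\end{equation}
The spherical mean of the left side is $R^{-\mu}{\sf y}'$. Testing $\tr W\le\Delta w+w\,\tr A$ with a cutoff shows that the mean of $\tr W$ on $\{R\le|Y|\le2R\}$ is $O((\omega+H)R^{-2})$. Now integrate.\eproof

We turn to perturbations $\gc+h$ of the round metric. Fix a point $P\in\SSphere^n$, and a cutoff $\chi_0\ge0$ supported away from $P$. Put $s_j=\sigma_j/\sigma_j(\frac12I)$. If $\|h\|_{C^{10}}$ is small, the implicit function theorem gives $\tilde w$ near $1$ and a small first spherical harmonic $\cc$ such that
\begin{equation}\label{LS}
s_k(\cA_{\gc+h}[\tilde w])=1+\cc,\qquad \chi_0(\tilde w-1)\perp\{\text{first harmonics}\}.
\end{equation}
Let $S(h)$ be the linearization in $h$ of $\cA[\tilde w]-\frac12I$. For a conformal Killing field $X$ of $\gc$ put
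\[
\cc(X)=\int\cc\,\Div X,\qquad \cL_Xh=L_Xh-\tfrac2n(\Div X)h,\qquad \cW(h)=\int|W'(h)|^2 .
\]

\begin{lemma}\label{expand}
There are a symmetric bilinear form $\cB$ with $\frac12\cW(h)\le\cB(h,h)\le2\cW(h)$, invariant under $O(n+1)$, and constants $C',C''>0$, such that for $\|h\|_{C^{10}}\le a$ and $|X|\le1$
\[
\cc(X)=C'\cB(h,\cL_Xh)+C''\!\int\tr S(h)^3\,\Div X+O\big(a^2\|\cL_Xh\|_{L^1}+a^4+a|\cc|\big).
\]
\end{lemma}

\bproof Let $g'=\tilde w^{-2}(\gc+h)$. The linearized scalar curvature is orthogonal to the first harmonics, so $\cc=O(a^2)$. Thus, to first order and up to a diffeomorphism, $g'=\gc+h^T$, where $h^T$ is the transverse traceless part of $h$. Also $S(h)=Lh^T/(2n-4)$ with $L=2-\Delta$. Expanding at $\frac12I$,
\[
s_k=1+k(s_1-1)+\tbinom k2(s_2-2s_1+1)+C''\tr S(h)^3+O(a^4),
\]
and $C''>0$ because $k\ge3$. We multiply by $\Div_{g'}X$ and integrate with respect to $g'$. The left side gives $\cc(X)+O(a|\cc|)$.

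For $j=1,2$ the gradient of $\int s_j\,dv$ is divergence free, and its trace is $\frac{n-2j}2s_j$. Pair it with $L_Xg'$, whose traceless part is that of $\tilde w^{-2}\cL_Xh$. We obtain
\[
\int s_j\Div_{g'}X\,dv_{g'}=\frac{2n}{n-2j}\,q_j(h,\cL_Xh)+O(a^2\|\cL_Xh\|_{L^1}),
\]
where $-q_j$ is the quadratic term of $\int s_j\,dv$ at fixed volume along $h^T$. By the second variation of total scalar curvature, and since $s_2=s_1^2-\frac4{n(n-1)}|A^\circ|^2$,
\[
q_1=\frac{\langle h^T,Lh^T\rangle}{4n(n-1)},\qquad q_2=2q_1+\frac{\|Lh^T\|^2}{n(n-1)(n-2)^2}.
\]
Adding up, the quadratic term is a positive multiple of the form with operator $L\big(n+2k-6+\frac{2(k-1)}{n-2}L\big)$. The linearized Bach tensor is a multiple of $(n-\Delta)S(h)$, so $\cW$ is a positive multiple of the form with operator $L(n-2+L)$. The ratio of the two operators lies in $[\frac12,2]$.\eproof

\section{The highest peak of a solution}\label{Peak}

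Consider a sequence of solutions in one of two situations: $(M,g)$ is fixed and the sequence blows up, or $M=\SSphere^n$ and $g\to\gc$ in $C^{10}$. By (K1), (K2) and the Evans--Krylov theorem, near a maximum point of the conformal factor the solutions approach a bubble $(x_0,\lambda)$. We assume that in some coordinates the conformal class contains $\gf+h$ with
\begin{equation}\label{H}
\lambda^j|\partial^jh(x)|\lesssim\delta^{0.45}(1+|x-x_0|/\lambda)^{C_1},\qquad j\le10.
\end{equation}
Here $\delta\to0$, and $C_1$ is independent of $n$. In the second situation the coordinates cover $\RR^n$. In the first they cover a fixed ball, and we assume $\delta\ge\lambda^7$.

Use the bubble to identify $\RR^n\cup\{\infty\}$ with the unit sphere. Let $P$ correspond to $\infty$, let $s$ be the distance to $P$, and let $D=(x-x_0)\cdot\nabla$. The solution becomes $w^{-2}(\gc+h)$, where $w\to1$ locally away from $P$ and $|\nabla^jh|\lesssim\delta^{0.45}s^{-C_2}$, $C_2=C_1+20$. Changing $(x_0,\lambda)$ by $o(\lambda)$, we may assume that $w$ satisfies the orthogonality condition in \eqref{LS}. Moreover
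\begin{equation}\label{apriori}
w\gtrsim s^2+\lambda^2,\qquad w\le1+o(1).
\end{equation}
The first inequality says that the peak is the highest one. The second follows by comparison with the Green's function of the conformal Laplacian. In the first situation it is asserted only where $|x-x_0|\to0$.

\begin{lemma}\label{spike}
Consider annuli or balls about $P$ of size $\varrho$, on which \eqref{apriori} holds with $w\gtrsim\varrho^2$, and whose rescaled metrics tend to the flat one in $C^4$. If $\sup w\to1$ on a compact subregion, then $w\to1$ locally uniformly.
\end{lemma}

\bproof Let $u=w^{-(n-2)/2}$. There is a function $u_0=1+o(1)$ in the kernel of the conformal Laplacian such that $u-u_0$ is a nonnegative supersolution. By the weak Harnack inequality, $u-u_0\to0$ in the mean.

Suppose $w/\varrho$ is not locally bounded below. Point selection and (K1) give a point $x'$ with $w(x')\ll\varrho$ such that $u\asymp u(x')$ on a ball of radius $\asymp w(x')$. Comparison with a Green's function gives $u-u_0\gtrsim(w(x')/\varrho^2)^{(n-2)/2}\gtrsim1$ on compact subregions, a contradiction. So (K1) gives equicontinuity.\eproof

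Put $s_1=\delta^{3/n}$. Cut off $h$ inside $\{s<s_1/8\}$ to obtain $\tilde h$, with $\|\tilde h\|_{C^{10}}\le\delta^{2/5}$. Let $\tilde w,\cc$ solve \eqref{LS} for $\tilde h$, and let $v=w-\tilde w$. The cutoff acts on a set of volume $O(\delta^3)$, and its effect on the integrals in Lemma \ref{expand} will always be negligible.

\begin{proposition}\label{inner}
There are radii $s_*\ge s_1$, $s_*\to0$, with the following properties.
\begin{enumerate}[(a)]
\item $|\cc|\lesssim s_*^n$, and $|\nabla^jv|\lesssim s_*^ns^{2-n-j}$ for $s\ge2s_*$ and $j\le2$.
\item If $s_*>s_1$, then $-v\gtrsim s_*^2$ on $\{s=2s_*\}$, $-\cc(D)\gtrsim s_*^n$, and $\cc(\lambda\partial_i)=o(s_*^n)$.
\end{enumerate}
\end{proposition}

\bproof Fix a small $\theta>0$. Let $s_*\ge s_1$ be the least number such that, for every $\varrho\in[s_*,\frac12]$, the mean of $|v|$ on $\{\varrho/4\le s\le4\varrho\}$ is at most $\theta\varrho^2$. By local convergence, $s_*\to0$.

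(a) By Lemma \ref{spike}, $w\to1$ inside these annuli. Lemma \ref{grad} then gives $r|\nabla w|\lesssim\sup_{B_r}|w-1|+r^2$ at the center of each ball $B_r$ there. Interpolating with the bound on the mean, we find that $|v|/s^2$ is as small as we please on $\{s\ge s_*/2\}$ if $\theta$ is small. By (K3), $v$ solves on $\{s\ge s_*\}$ a linear equation with right side $-\cc$, whose operator is close to $\frac{2k}n(\Delta+n)$ in scale invariant norms. The weighted Schauder estimate with the non-indicial weight $s^{3-n}$, together with the orthogonality condition, gives $|\nabla^jv|\lesssim s_*^{n-1}s^{3-n-j}$.

Write $|v|_2=|v|+|\nabla v|+|\nabla^2v|$. By concavity of $f$,
\begin{equation}\label{veq}
\tfrac{2k}n(\Delta+n)v+\cc=N+O\big(\delta^{2/5}(|v|_2+|\cc|)+|v||v|_2+|\nabla v|^2\big),
\end{equation}
where $0\le N\lesssim|v|_2^2$. As $\delta^{2/5}\ll s_*^2$, the right side has integral $O(s_*^n)$, and the error term has integral $o(s_*^n)$. The Green's function of $\Delta+n$ now gives (a).

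(b) By \eqref{cone}, $u=w^{-(n-2)/2}$ satisfies
\begin{equation}\label{super}
-\Delta_{\gc+h}u\ge n(u-1)-C\delta^{0.45}s^{-C_2}u .
\end{equation}
On a small fixed cap about $P$, the function $1-C(\delta^{2/5}+s_*^n)s^{-C_2}$ is a strict subsolution wherever it is positive, and this remains true as $C$ increases. So it lies below $u$. Thus $u\ge1-o(s_*^2)$ for $s\ge s_*/8$.

Since $s_*>s_1$, the mean of $|v|$ on the annulus with $\varrho=s_*$ equals $\theta s_*^2$. The weak Harnack inequality for \eqref{super} gives $-v\gtrsim s_*^2$ on $\{s=2s_*\}$. By (a) there is therefore $s_2\asymp s_*$, $s_2\ge2s_*$, at which the spherical mean of $v$ has derivative $\gtrsim s_*$. Multiply \eqref{veq} by $\cos s=-\frac1n\Div D$ and integrate over $\{s\ge s_2\}$. The boundary term is $\gtrsim s_*^n$, and $N$ contributes with the same sign up to $o(s_*^n)$. So $-\cc(D)\gtrsim s_*^n$. The harmonics $\Div(\lambda\partial_i)$ vanish at $P$, so the same computation gives $o(s_*^n)$ for them.\eproof

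Near $P$ we use the coordinates $Y=(x-x_0)/|x-x_0|^2$. The solution is then $4\lambda^2\hat w^{-2}(\gf+h)$, where $h$ now denotes the transformed tensor, and
\[
\hat w=w_0w,\qquad w_0=1+\lambda^2|Y|^2,\qquad f(\cA[\hat w])=2\lambda^2 .
\]
At $R_*=4s_*/\lambda$, Proposition \ref{inner}(a) gives
\begin{equation}\label{yR}
R_*^\mu|\partial\hat w|\lesssim\lambda^2R_*^{2+\gamma}\asymp(s_*^n/\lambda^p)^{1/k}.
\end{equation}

\section{Proof of Theorem \ref{Pos}}\label{SecPos}

Assume that $(M,g)$ is not conformally round. By the degree argument of \cite[Section 5]{LN}, it suffices to exclude blow-up for $f(\cA_g[w])=\frac12w^q$, $0\le q\le1$. Suppose that blow-up occurs. By \cite[Theorem 1.3]{LL2}, $q\to0$.

\step1 We show that $s_*^n=o(\lambda^p)$.

Use conformal normal coordinates \cite{LP} at the peak. Then $h=h_2+h_3+O(|x|^4)$ with $h_j$ homogeneous of degree $j$, $|h_2|\asymp|W(0)|$ and $|h_3|\asymp|\nabla W(0)|$. Put
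\[
\delta=q+\lambda^4|h_2|^2+\lambda^6|h_3|^2+\lambda^p .
\]
After scaling the metric, the equation on the unit sphere reads $f=\frac12(\zeta w)^q\ge\frac12$, where $\zeta\asymp s^{-2}$ and $\zeta\to1+|x-x_0|^2/\lambda^2$ locally. On $\{s\ge s_1/16\}$ this factor is $1+O(\delta^{4/5})$, with derivatives. So Section \ref{Peak} applies when the factor, cut off near $P$, is included in \eqref{LS}. It adds $-kq\int\log\zeta\,\Div D+o(\delta)$ to $\cc(D)$, and the first term is $\asymp q$.

We have $\cL_Dh_j=jh_j$, and $\cB(h_2,h_3)=0$ by parity. The quartic remainder contributes $o(\delta)$, because $\lambda^8=o(\lambda^p)$. By Lemma \ref{expand} and Proposition \ref{inner},
\[
c(\delta-\lambda^p)-o(\delta)\le\cc(D)\le-cs_*^n+C\delta^3 .
\]
Hence $\delta\asymp\lambda^p$ and $s_*^n=o(\lambda^p)$. In particular $\lambda^q\to1$.

\step2 We show that the limit has a Ricci-flat end.

In the coordinates $Y$ we have $|\partial^jh|\lesssim|Y|^{-2-j}$. By \eqref{yR} and Lemma \ref{mean}, ${\sf y}(R)\le o(1)+CR^{\gamma-2}$ for large $R\le R_*$. So the spherical mean of $\hat w$ is at least $1-CR^{-2}-o(1)$. By Lemma \ref{spike} and (K1), $\hat w$ converges outside a large ball to a $C^{1,1}$ function $w_\infty$, with $w_\infty\to1$ and $|Y||\partial w_\infty|\to0$ at infinity. Since $\Delta w_\infty\ge-C|Y|^{-4}$, its spherical mean is $1+O(R^{-2})$.

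Let $g'=w_\infty^{-2}(\gf+h)$ and $T=T_1(A_{g'})$. Then $T\ge0$ is weakly divergence free. Testing with a radial cutoff, $\tr T$ has integral $O(R^{n-4})$ on $\{R\le|Y|\le2R\}$. By \eqref{cone}, $T(\nu,\nu)\le\tr T/(n-2-\gamma)$. Let $V=\zeta(R)R^{4-n}\nabla R$, where $\zeta$ increases from $0$ to $1$ and is supported far out. As $\gamma<1$,
\[
T\cdot\nabla V\ge\zeta R^{3-n}\big((1-o(1))\tr T-(n-3)T(\nu,\nu)\big)\ge c\,\zeta R^{3-n}\tr T .
\]
Cutting off $V$ at radius $R$ costs $O(1/R)$. So $T=0$, and $g'$ is Ricci-flat near infinity.

\step3 We conclude with the positive mass theorem.

The equation $\cA[w_\infty]=0$ gives $w_\infty=1+O(|Y|^{-2})$, so $g'$ is asymptotically flat. A Ricci-flat end of this kind has coordinates of order $n-1$ \cite{BKN}, and hence zero mass. Let $G$ be the Green's function of the conformal Laplacian of $g$ at the blow-up point. By the comparison used for \eqref{apriori}, $G^{4/(n-2)}g=\varphi^{4/(n-2)}g'$ on the end, where $\varphi\le1$ is $g'$-harmonic and tends to $1$. So the complete scalar-flat metric $G^{4/(n-2)}g$ has nonpositive mass. By \cite{SY,Lo} it is Euclidean, and $(M,g)$ is conformally round, a contradiction.\eproof

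\section{Construction of the metrics}\label{Constr}

From now on $p\ge8$.

\subsection{Tensors of Hopf type}

Write $x=(y,z)\in\RR^m\times\RR^N$, where $4\le m\le7$ and $4$ divides $N$. Put $r=|z|$. Let $J_1,J_2,J_3$ be a quaternionic structure on $\RR^N$, and $\eta_a=J_az\cdot dz/r$. For a complex function $F(y,r)$ put
\[
[F]=\re F\ \frac{\eta_2^2-\eta_3^2}{\sqrt2}+{\rm Im}\,F\ \frac{2\eta_1^2-\eta_2^2-\eta_3^2}{\sqrt6}.
\]
The tensor $r^2[1]$ is polynomial. We regard $F$ as a function on $\HH^{m+1}$, with hyperbolic derivatives $\nabla$ and distance $d$. An isometry of $\HH^{m+1}$ extends to a M\"obius map preserving $z/r$. For a Killing field $X$ of $\HH^{m+1}$ we have $\cL_X[F]=[XF]$.

The \emph{base point} of a bubble with $x_0=(y_0,z_0)$ is $\xi=(y_0,r_0)$, where $r_0^2=|z_0|^2+\lambda^2$. In this section $A$ denotes constants independent of $n$ and $\eps$. We call $G$ \emph{tame} at $\xi$ if $|\nabla^jG|\le A|G(\xi)|e^{Ad(\xi,\cdot)}$ for $j\le2$.

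\begin{lemma}\label{local}
Let $F,G$ be tame at $\xi$, with $\re(\bar FG)\ge|F||G|/A$ at $\xi$. If $n\ge n_0(A)$, then $|W'([F])|\gtrsim|F|r^{-2}$ at the points over $\xi$. Moreover, for every bubble with base point $\xi$,
\[
\cB([F],[G])\gtrsim|F(\xi)||G(\xi)|(\lambda/r_0)^4 .
\]
\end{lemma}

\bproof Suppose first that $F,G$ are constant. The stabilizer of $z_0$ in $Sp(N/4)Sp(1)$ acts irreducibly on the traceless quadratic forms in $\eta_1,\eta_2,\eta_3$. So $\cB([F],[G])=\re(\bar FG)\,\cB([1],[1])$.

On the quaternionic orthogonal complement of $z$, O'Neill's formula shows that $\eta_a^2$ has linearized sectional curvatures $-3r^{-2}\langle J_aU,V\rangle^2$. These three curvature tensors have norm of order $Nr^{-2}$. They are nearly orthogonal, and their trace parts are $O(r^{-2})$. Hence $r^2|W'([F])|/|F|$ is a constant of order $N$. In particular $\cB([1],[1])\asymp(\lambda/r_0)^4$.

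For variable $F$, the terms of $W'([F])$ containing derivatives of $F$ are only $O(\sqrt N)r^{-2}(|\nabla F|+|\nabla^2F|)$. It remains to compare $F$ with $F(\xi)$ in $L^2(r^{-4}e^{(n-4)\omega}dx)$, and likewise for $G$. Normalize $\xi=(0,1)$. This measure is a multiple of
\[
(\cosh d-\vartheta\cdot z_0)^{4-n}\,dv_{\HH^{m+1}}\,d\vartheta,\qquad\vartheta=z/r,\quad|z_0|\le1 .
\]
Its density times $(1+\cosh d)^{n-4}$ decreases in $d$. So the mean of $d^2e^{2Ad}$ tends to $0$ as $n\to\infty$, uniformly in $z_0$. Since $\frac12\cW\le\cB\le2\cW$, the lemma follows.\eproof

\subsection{The profile}

Let $\Omega=y_1\partial_{y_2}-y_2\partial_{y_1}$, and let $e_\Omega$ be the corresponding unit covector. The next lemma is proved in the appendix.

\begin{lemma}\label{plug}
Give $\RR^m$ the metric $|d\hat y|^2/(1+|\hat y|^2)$. There are a function $\phi$, bounded with all its derivatives, a union ${\mathcal C}$ of orbits of $\Omega$, and $c_0>0$ with the following properties. Within distance $3c_0$ of ${\mathcal C}$, $\Omega\phi=0$ and $|\Omega|$ is bounded below. At distance at least $c_0$ from ${\mathcal C}$, the gradient of $\log(1+|\hat y|^2)+\phi$ is bounded below.
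\end{lemma}

We choose in turn small $\sigma_0,b_0,\beta>0$, large integers $K,e$, then $n$, then small $\vartheta_1,\vartheta_2,\vartheta_0$. Finally $\eps\to0$.

Put $U_1(t)=t^4-t^2$ and $V_1(t)=t^2$. Choose a smooth $U_0$, equal to $U_1$ for $t\le0.9$ and to $0$ for $t\ge1$, such that $U_0'/|U_0|$ is positive on $[0.9,1)$ and tends to $\infty$ at $1$. Choose a smooth $V_0$, positive for $t>0$, equal to $t^2$ near $0$ and to $1+b_0t^{-2}$ for $t\ge\frac12$. For $\theta\in[0,1]$ and $\alpha\in[\frac12,2]$ let $U_\theta,V_\theta$ be the convex combinations, and put
\[
\Pi_\theta=\alpha U_\theta+i\beta V_\theta,\qquad\Lambda=t\partial_t\log|\Pi_\theta|,\qquad\Sigma=\alpha\partial_\alpha\log|\Pi_\theta|=\frac{\alpha^2U_\theta^2}{|\Pi_\theta|^2}.
\]
For small $\beta$:
\begin{enumerate}[(P1)]
\item $\Lambda\ge\frac12$ for $t\le0.6$, and $\Sigma\ge1-b_0$ for $0.6\le t\le0.8$;
\item for $t\ge0.8$, $\Lambda<0$ if $\theta=0$, and for every $\theta$, $\Lambda=0$ implies $\Sigma\le b_0$.
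\end{enumerate}
To see the last claim, write $\Lambda=0$ as $\alpha^2UU'=-\beta^2VV'$. For $t\ge1$ use $tU'\ge2U\ge0$ and $tV'\ge-2b_0V$. For $t<1$ the equation forces $t\to1$ as $\beta\to0$, and there $U'/|U|\to\infty$.

So $|\Pi_\theta|$ has a peak whose height responds to $\alpha$, while its other critical values hardly do.

\subsection{The metric}

Put $\rho=\eps^{1/(4e)}$ and $E=\eps\rho^\gamma$. Let
\[
a(x)=\eps\Big(1+\frac{|x|^2}{\rho^2}\Big)^{-2e}\exp\Big(-\frac{|x|^2}{1-|x|^2}\Big)\quad\text{for }|x|<1,
\]
and $a=0$ elsewhere. For $|y|<1$ write $a(y)=a(y,0)=\eps\exp(-\tau(y))$. Define a radial diffeomorphism $y\mapsto\hat y$ onto $\RR^m$ by $\tau=\sigma_0\log(1+|\hat y|^2)$. Put
\begin{gather*}
\alpha=\exp(-\sigma_0\phi(\hat y)),\qquad\theta=\Theta\big(\eps^2a(y)^{-1/K}\big),\\
\ell=\alpha^{1/4}\Big(a(y)^{-1/e}+\big(\eps^{0.45k}/a(y)\big)^{2/p}\Big)^{-1},\qquad t=r/\ell .
\end{gather*}
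Here $\Theta$ is smooth, $\Theta(s)=s$ for $s\le\frac12$, $\Theta=1$ for $s\ge2$, and $0\le s\Theta'\le\Theta$. Define $F=F^0+F^1+iF^c$, where
\begin{gather*}
F^0=(1-\theta)\,a(x)\,\Pi_0(t),\qquad F^1=\chi_1(|x|)\,\theta\,a(y)\,\Pi_1(t),\\
F^c=\vartheta_0E\,r^{2e}(\rho^2+|x|^2)^{-e-\gamma/4}(1+|x|^2)^{-e+\gamma/4}.
\end{gather*}
The cutoff $\chi_1$ equals $1$ on $[0,2]$, is positive on $[0,3)$, equals $\exp(-1/(3-s))$ just below $3$, and vanishes beyond. For $|y|\ge1$ we put $F^0=0$. There we put $F^1=\eps^{0.45k}\chi_1r^4$ if $p=8$, and $F^1=0$ if $p>8$.

We add two small terms. Let $H_1(z)$ be the tensor of Lemma \ref{chiral} below, with $e_1,e_2,e_3$ replaced by $e_\Omega,dy_3,dy_4$. Put
\[
h^{(1)}=\vartheta_1\,\chi_2(\hat y)\,\chi_3\big(a(y)/\eps^{0.4k}\big)\,a(y)\,H_1(z/\ell).
\]
Here $\chi_2=1$ within $2c_0$ of ${\mathcal C}$ and $\chi_2=0$ beyond $3c_0$, while $\chi_3=0$ on $[0,\frac12]$ and $\chi_3=1$ on $[1,\infty)$. Let $h^{(2)}=\vartheta_0\vartheta_2E\,H_2$, where $H_2$ is the fixed $\Omega$-invariant tensor of Lemma \ref{drift}, supported away from the axis $\{z=0\}\cup\{\infty\}$. Finally
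\[
h=[F]+h^{(1)}+h^{(2)},\qquad g_\eps=\frac4{(1+|x|^2)^2}(\gf+h).
\]

We use two charts, $x$ and $x/|x|^2$. A point $\xi=(y_0,r_0)$ is described in a chart in which $|\xi|\le3$. We call it \emph{deep} if $r_0\le\eps^K$.

\begin{lemma}\label{design}
\begin{enumerate}[(a)]
\item $g_\eps$ is smooth on $\SSphere^n$, and $\|g_\eps-\gc\|_{C^{10}}\lesssim\eps^{0.9}$.
\item $|\nabla^jF|\le A|F|$ for $j\le3$. In either chart, for bounded $y$, $|z|\le r'\le1$ and $j\le10$, we have $|\partial^jh(y,z)|\lesssim|F(y,r')|^{0.95}r'^{-j}$.
\item Every $\xi$ is of one of the following types.
\begin{itemize}
\item[(U)] $r\partial_r\log|F|\ge1/A$ at $\xi$.
\item[(G)] There is a Killing field $X$ of $\HH^{m+1}$, with $|X|\lesssim1$ on $\SSphere^n$, such that $XF$ is tame at $\xi$. At $\xi$ we have $\re(\bar F\,XF)\ge|F||XF|/A$ and $|XF|\gtrsim|F|^{1.1}$. If $\xi$ is deep, $|XF|\gtrsim|F|$.
\item[(C)] $0.6\le t\le0.8$, and $\hat y$ is within $c_0$ of ${\mathcal C}$.
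\end{itemize}
In cases (G) and (C), $|F(\xi)|^2\lesssim\eps r_0^p$. If in these cases $\xi$ is deep, then $0.6\le t\le2$, $|y_0|\to1$ and $|F(\xi)|^2\gtrsim\eps^{0.9k}r_0^p$.
\end{enumerate}
\end{lemma}

\bproof Let $\varsigma=\min\{\rho+|y|,(1-|y|)^2\}$. Each $y$-derivative of $a,\alpha,\theta,\ell$ costs a factor $\varsigma^{-1}$. We have $\ell\lesssim\varsigma^4$, and $a$ vanishes to infinite order in $\varsigma$ at $|y|=1$.

(a) Near $|y|=1$ the terms $F^0$ and $h^{(1)}$ vanish and $\theta=1$. There $F^1/\chi_1$ is a polynomial in $r^2$. The coefficient of $r^2$ is flat at $|y|=1$, and that of $r^4$ is
\[
a\alpha\ell^{-4}=\big(a^{\frac14-\frac1e}+\eps^{0.9k/p}a^{\frac14-\frac2p}\big)^4 .
\]
This extends smoothly by the value prescribed above, because $p\ge8$. In the second chart $F^c$ is $r^{2e}$ times a smooth function. So $g_\eps$ is smooth. On the supports of $F^0$ and $h^{(1)}$ we have $\ell\asymp a^{1/e}$, so their derivatives up to order $10$ are $O(a^{0.99})$. Those of $[F^1]$ are $O(\eps^2)$, and those of $[iF^c]$ are $O(\eps\rho^{-10})$.

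(b) There is no cancellation: $|F|$ is comparable to $|F^0|+|F^1|+F^c$. Call a term negligible if it is $o(F^c)$ together with its derivatives. The bound on $\nabla^jF$ holds term by term, except in two regions.
\begin{itemize}
\item Where $r\ge\varsigma$. The part of $F^1$ depending on $a,\alpha,\theta$ is negligible there, and so is $F^0$ if $|x|\ge\frac12$. If $|x|\le\frac12$, then $F^0=i\beta a(x)(1-\theta)(1+b_0\ell^2/r^2)$, and the last two factors are $1+o(1)$ in $C^3$.
\item Where $r$ exceeds the square of the distance to the edge of the support of $a(x)$ or of $\chi_1$. The corresponding term is negligible there.
\end{itemize}
The second bound also holds term by term. For $F^0$ and $h^{(1)}$ with $r'\ge\ell$, use the bound $O(a^{0.99})$ and $a(y)\lesssim|F(y,r')|^{0.99}$. In the other cases at most a factor $\rho^{-10}\lesssim|F|^{-0.01}$ is lost.

(c) For $t\le2$ we have $F=a(y)\Pi_\theta(t)$ up to a relative error $o(1)$, also after differentiation along the fields used below. So $t\le0.6$ gives (U).

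Let $0.6\le t\le2$. If $|\Lambda|$ is bounded below, take for $X$ plus or minus the dilation about $(y_0,0)$. Otherwise let $V$ be a constant vector which at $y_0$ has unit length in the metric of Lemma \ref{plug}. Let $X_V=V+(V\log\ell)(y_0)\,(x-(y_0,0))$, so that $X_Vt=0$ at $\xi$. Then at $\xi$
\[
X_V\log|F|=-\sigma_0\big(V\log(1+|\hat y|^2)+\Sigma\,V\phi\big)+O(1/K)+o(1).
\]
If $t\le0.8$ and we are not in case (C), then (P1) and Lemma \ref{plug} provide $V$ for which this is bounded below. If $t\ge0.8$, then (P2) gives $\Sigma\le2b_0$, and also that $\theta$ is not small, so that $|\hat y|\ge1$. A radial $V$ then works. The function $X_VF$ is tame. Indeed, within distance $\varsigma^2$ of $y_0$ the $V$-derivatives of $\tau,\alpha,\log\ell$ stay bounded, and farther away every power of $1/\ell$ is absorbed by $e^{Ad}$. So (G) holds.

Now let $t\ge2$ or $|y|\ge1$. Fix a small $c_1$. Where $r\le c_1(\rho+|y|)$, the terms $F^1$ and $F^c$ grow at least linearly in $r$, while $r\partial_r\log|F^0|\ge-b_0$, negligible terms aside. So (U) holds there if $|F-F^0|\ge b_0^{1/3}|F^0|$. It also holds at points with $|x|\ge3$ whose height in the second chart is small.

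The remaining points are not deep, and we take $X=-x\cdot\nabla$. Since $|y\cdot\nabla\log\alpha|\le\frac12+Cy\cdot\nabla\tau$ with $C$ depending only on $\phi$, we have, wherever $F^0$ is not negligible,
\begin{gather*}
X\log|F^0|\ \text{ is comparable to }\ |x\cdot\nabla\log a|+t^{-2},\qquad|x\cdot\nabla\log a|\ge\frac{4e|x|^2}{\rho^2+|x|^2},\\
X\log F^c=\frac\gamma2+\Big(2e-\frac\gamma2\Big)\frac{|x|^2}{1+|x|^2}-\Big(2e+\frac\gamma2\Big)\frac{\rho^2}{\rho^2+|x|^2}.
\end{gather*}
The negative term is absorbed by $\gamma/2$ when $|x|/\rho$ is large. For bounded $|x|/\rho$ it is absorbed by $XF^0$, as $F^c\lesssim\eps\rho^{\gamma/2}(|x|/\rho)^2$. The term $XF^1$ is $O(\eps^2)$. This can be ignored if $|x|\le\rho$ or $r\ge c_1(\rho+|y|)$, since there $|XF|\gtrsim\eps^{1.1}$. Elsewhere $|F-F^0|\le b_0^{1/3}|F^0|$, so $|X(F-F^0)|\le Cb_0^{1/3}|XF^0|$.

Thus $|XF(\xi)|$ is comparable, uniformly in $n$, to the sum of the displayed positive weights times the corresponding terms. By the argument in (b), these products have bounded logarithmic gradient and control the derivatives of $XF$. So (G) holds.

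The final assertions follow from $\eps^{0.9k}\ell^p\lesssim a^2\lesssim\eps\ell^p$ and $p\ge8$.\eproof

By (b), the terms $h^{(1)},h^{(2)}$ change the quantities in Lemma \ref{local} by a relative error $O(\vartheta_1+\vartheta_2)$, for all the fields $X$ used above. We take $\vartheta_1,\vartheta_2$ so small that these errors, and the scale invariant $C^3$ size of $h^{(1)},h^{(2)}$ relative to $|F|$, are small.

\section{Proof of Theorem \ref{Main}}\label{SecMain}

Suppose that, along a sequence $\eps\to0$, the metric $g_\eps$ is conformal to a metric with $\sigma_k$ constant. At a maximum of the conformal factor its Schouten tensor is positive definite. So it is admissible everywhere, hence smooth, and we may normalize $f=\frac12$. We use the first chart if the maximum point has $|x|\le\frac12$, and the second otherwise. Let $(x_0,\lambda)$ be the bubble, let $\xi$ be its base point, and put
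\[
\delta=|F(\xi)|^2(\lambda/r_0)^4 .
\]
By Lemma \ref{design}(a),(b), there is $C_1$ independent of $n$ such that
\begin{equation}\label{hb}
|\partial^jh|\lesssim|F(\xi)|^{0.9}r_0^{-j}(1+|x-x_0|/r_0)^{C_1},\qquad j\le10 .
\end{equation}

\step1 We show that $\lambda\ge\lambda_*r_0$ for a constant $\lambda_*>0$ which does not depend on $H_1,H_2$ or the $\vartheta_i$.

Suppose $\lambda/r_0$ is small. Apply a diffeomorphism supported in $B(x_0,r_0/2)$, of scale invariant size $O(|F(\xi)|)$, which makes $h$ and $\partial h$ vanish at $x_0$. Then \eqref{hb} implies \eqref{H}. The linearized Weyl tensor changes by $o(|F(\xi)|r_0^{-2})$, so Lemma \ref{local} gives $\cW(h)\asymp\delta$. Since $W'(\cL_Dh-2h)=(x-x_0)\cdot\partial W'(h)$, we have $\cW(\cL_Dh-2h)\lesssim(\lambda/r_0)^2\delta$. By Lemma \ref{expand}, $\cc(D)\gtrsim\delta$. But Proposition \ref{inner} gives $\cc(D)\le C\delta^3$, a contradiction.

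From now on $\lambda\asymp r_0$ and $\delta\asymp|F(\xi)|^2$, and \eqref{H} holds in the chart. For every conformal Killing field $X$ with $|X|\lesssim1$ on the original sphere, Lemma \ref{expand} gives
\begin{equation}\label{quad}
\cc(X)=C'\cB(h,\cL_Xh)+O(\delta^{6/5}/\lambda).
\end{equation}
The factor $1/\lambda$ can be dropped if $X$ is bounded in the metric of the bubble. So $|\cc|\lesssim\delta$, and $s_*^n\lesssim\delta$ by Proposition \ref{inner}.

\step2 We show that $\xi$ is not of type (U).

Otherwise let $X=D+z_0\cdot\partial_z$ be the dilation about $(y_0,0)$. By Lemma \ref{local}, $\cc(X)\gtrsim\delta$. By Proposition \ref{inner}, $\cc(X)\le C\delta^3$, a contradiction.

Hence $\delta\lesssim\eps\lambda^p$.

\step3 We show that there is no second bubble, and that $s_*^n\lesssim\eps^{n/8}+\delta^3$.

We have $|h(x_0)|\lesssim\delta^{0.45}\lesssim\eps^{0.4}\lambda$. So in the coordinates $Y$,
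\[
|\partial^jh|\lesssim\eps^{0.4}(1+|Y|)^{-1-j}\qquad\text{for }|Y|\lesssim1/\lambda .
\]
By \eqref{yR} and Lemma \ref{mean}, ${\sf y}\le o(1)$ on $[1,R_*]$. So the spherical means of $\hat w$ tend to $1$ there. By Lemma \ref{spike}, $w\to1$ uniformly on the whole sphere.

This allows comparison on a cap $\{\lambda|Y|\le s_0\}$ with $s_0$ small. Let $\Psi<0$, $\Psi=o(1)$, satisfy $|\Psi|\gg\delta^{2/5}$ on the boundary of the cap, and
\begin{multline}\label{bar}
D^2\Psi-C\big(|\partial^2h|+|\partial h|^2+|\partial\Psi|^2+|h||D^2\Psi|\\
+\lambda^2(|h|+|Y||\partial h|+|\Psi|+|Y||\partial\Psi|)\big)I\in\Gamma_k
\end{multline}
with $C$ large. It is enough that at each point a smooth function touching $\Psi$ from below satisfies \eqref{bar}. We claim that
\begin{equation}\label{comp}
|\hat w-w_0|\le|\Psi| .
\end{equation}
For small $\kappa\ge0$ let $b_\kappa^\pm=(1\mp\kappa)+(1\pm3\kappa)\lambda^2|Y|^2\pm\Psi$. By \eqref{bar}, $\cA[b^+_\kappa]\in2\lambda^2I+\Gamma_k$ and $\tr\cA[b_\kappa^-]<2n\lambda^2$. So $b^+_\kappa$ cannot touch $\hat w$ from below and, by \eqref{cone}, $b^-_\kappa$ cannot touch it from above. For fixed $\kappa>0$ we have $b^+_\kappa<\hat w<b^-_\kappa$, because $w\to1$. Decreasing $\kappa$ to $0$ proves \eqref{comp}.

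The function $\Psi=-\eps^{1/4}(s_0^2+|Y|^2)^{-\gamma/4}$ meets these requirements. If $s_*>s_1$, Proposition \ref{inner}(b) now gives $s_*^2\lesssim\eps^{1/4}$, as claimed.

If $\xi$ is not deep, then $|F(\xi)|\ge F^c\gtrsim\eps^{2eK+2}$. As $n$ is large,
\begin{equation}\label{shallow}
|\cc|\lesssim\delta^3\qquad\text{if $\xi$ is not deep.}
\end{equation}

In Steps 4--6 we assume that $\xi$ is deep. Then we are in the second chart, $\lambda\lesssim\eps$, and $x_0$ tends to a point $x_\infty$ of $\{z=0,|y|=1\}$.

\step4 We show that the deviation from the bubble has exact order $E|Y|^{-\gamma}$.

Near $Y=0$ the coordinates $Y$ agree to first order with the first chart, and the axis lies within $O(\eps)$ of an $m$-plane. Let $d_0$ be the distance to this plane. By the definition of $h$,
\begin{equation}\label{hY}
|\partial^jh|\lesssim E(\rho+|Y|)^{-\frac\gamma2-j}(1+|Y|)^{\frac\gamma2-2}
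+\frac{\eps\,{\bf 1}_{\{|Y|\le\rho^{1/2}\}}}{(1+|Y|/\rho)^{4e}(d_0+\eps^{1/2})^{j}}
\end{equation}
for $j\le2$, and for $j\le4$ if $|Y|\ge\rho^{1/2}$. In the latter region $[F^0],[F^1],h^{(1)}$ contribute only $o(1)$ times the right side, since they are $O(\eps^{5/4})$ in $C^{10}$ and vanish to second order on the axis. In the appendix we prove:

\begin{lemma}\label{barrier}
There is $\Psi$ as in Step 3 with $|\Psi|\lesssim E|Y|^{-\gamma}$ for $|Y|\ge10\rho^{1/2}$.
\end{lemma}

By \eqref{comp} and Proposition \ref{inner}(b),
\begin{equation}\label{up}
|\hat w-w_0|\lesssim E|Y|^{-\gamma}\quad(|Y|\ge10\rho^{1/2}),\qquad s_*^n\lesssim E^k\lambda^p+\delta^3 .
\end{equation}

For the lower bound, note that $h(\rho\,\cdot)/\eps$ converges in $L^1_{\rm loc}$ to $h_\infty=[i\beta(1+|Y|^2)^{-2e}]$. The tensor $W'(h_\infty)$ is nonzero and lies in some $L^q$ with $q<\infty$, so it is not harmonic. Applying the adjoint of $W'$ to a suitable test tensor, we get a transverse traceless $S$, supported in some ball $B_L$, with $\int A'(h_\infty)\cdot S\ne0$. Pair $W=\cA[\hat w]/\hat w$ with $S(\cdot/\rho)$. The Hessian of $\hat w$ drops out, and $|W|\le\tr W$. So $\int_{B_{L\rho}}(\tr W+|\partial\hat w|^2)\gtrsim\eps\rho^{n-2}$.

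Up to the errors on the right of \eqref{ptw}, whose integral is $o(\eps\rho^{n-2})$, this integrand is controlled by $\Delta\hat w+\tr A'(h)$. By the divergence theorem, ${\sf y}(L\rho)\gtrsim\eps\rho^\gamma=E$. By \eqref{hY}, the errors in Lemma \ref{mean} from $L\rho$ on add up to $o(E)$. Hence
\begin{equation}\label{low}
{\sf y}(R)\gtrsim E\qquad\text{for }R\ge L\rho,\ \lambda R\to0 .
\end{equation}
The constants in \eqref{up} and \eqref{low} do not depend on $\vartheta_0$. For small $\vartheta_0$ and $R\ge\rho^{1/2}$, the term $\chi$ can therefore be omitted from ${\sf y}$.

\step5 We obtain $C^2$ convergence in the degenerate region.

Let $\Phi=|Y|^{-\gamma}$. Take $R=1$, or $R\to\infty$ with $R\le R_*$. By \eqref{up} and Lemma \ref{grad}, $(\hat w(R\,\cdot)-1)/(ER^{-\gamma}+\lambda^2R^2)$ converges locally uniformly on $\RR^n\setminus\{0\}$. The limit $\psi$ has scale invariant Lipschitz bounds near $0$, and in the viscosity sense
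\[
f(D^2\psi+B)=b,\qquad|\psi-\tfrac b2|Y|^2|\le C\Phi .
\]
If $R\to\infty$ then $B=0$. If $R=1$ then $b=0$ and $B=\vartheta_0(B^c+\vartheta_2B_2)$. Here $B^c$ comes from the limit of $F^c/(\vartheta_0E)$, and $B_2=A'(H_2)$. We have $|B|\lesssim\vartheta_0|Y|^{-2}\min\{|Y|^{-\gamma/2},|Y|^{-2}\}$.

Suppose first that $B=0$ and $b=0$. By \eqref{cone}, $-\psi$ is a supersolution of the uniformly elliptic operator $T^\nu\cdot D^2$, which annihilates $\Phi$. So the minimum of $-\psi/\Phi$ over $\{|Y|=r\}$ is nondecreasing in $r$. Let $M_0$ be its limit at $0$. By the strong maximum principle, every blow-up of $\psi$ at $0$ equals $-M_0\Phi$, and admissibility gives $M_0\ge0$. Comparison with multiples of $\Phi$ outside small spheres then shows that $\psi=-M_0\Phi$. Here and below, comparisons are made strict by adding small multiples of $|Y|^{-\gamma/2}$.

In general, the case just treated applies to blow-ups of $\psi$ at $0$. So $-\psi/\Phi\to M_0$ uniformly on some sequence of spheres shrinking to $0$. If $b=0$, then $M_0\asymp1$ by \eqref{low}. If $b>0$, comparison shows that $\psi$ is the radial solution with $(\psi'/|Y|)^k=b^k+(\gamma M_0)^k|Y|^{-n}$.

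If $R=1$, compare with the radial functions vanishing at infinity with derivatives $\gamma r^{-\mu}(M_0\pm o(1)\pm C\vartheta_0m(r))$. Here $m$ increases from $0$, with $rm'\asymp\min\{r^{\gamma/2},r^{-1}\}$. This gives
\begin{equation}\label{psi}
\psi=-M_0\Phi+O\big(\vartheta_0\min\{|Y|^{-\gamma/2},\Phi\}\big).
\end{equation}
By (K3), for small $\vartheta_0$ this holds with scale invariant derivatives.

In all cases the limit is smooth and has $T_{k-1}>0$. By (K3) the convergence is in $C^2_{\rm loc}$. Hence
\begin{equation}\label{C2}
|\cA[\hat w]|\lesssim E|Y|^{-2-\gamma}+\lambda^2\qquad\text{for }1\le|Y|\le R_* .
\end{equation}

\step6 We show that, for a unit translation $X$ of the chart,
\begin{equation}\label{flux}
\cc(X)=C_*E^k\lambda^p(\cF_X+o(1))+O(\delta^3),\qquad\cF_X=\int_{\RR^n}\Div T_k(D^2\psi+B)\cdot X .
\end{equation}
Here $C_*\ne0$ depends only on $n$ and $k$, $\psi$ is the limit for $R=1$, and $X$ is written in the coordinates $Y$, where it is quadratic.

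We use the identity behind the Kazdan--Warner condition for $\sigma_k$ \cite{Han}. For any metric $g'$,
\[
\Div(T_k^\circ X)=\cE-\tfrac{n-k}nX\sigma_k,\qquad\cE=\Div T_k\cdot X+\tfrac12T_k^\circ\cdot L_Xg' .
\]
The vector $\Div T_k$ is linear in the Cotton tensor and of degree $k-1$ in $A$. So $\cE$ vanishes with $h$, and involves only two derivatives of the conformal factor.

Apply the identity to $\tilde w$ on the whole sphere, with the field $\lambda X$. It shows that $\cc(\lambda X)$ is a nonzero multiple of $\int\cE(\tilde w)$, up to $O(\delta^{2/5}s_*^n)$. Let $R_E$ be defined by $\lambda^2R_E^2=ER_E^{-\gamma}$. By Proposition \ref{inner}(a) and \eqref{C2}, we can replace $\int\cE(\tilde w)$ by $\int_{|Y|\ge R_E}\cE(w)$ with an error $O(\delta^{1/3}s_*^n)$. Note that $\delta^{1/3}=o(\lambda)$.

Now apply the identity to $w$ on $\{|Y|\ge r\}$, with $r$ small and fixed. The last integral equals the flux through $\{|Y|=r\}$ minus $\int_{r\le|Y|\le R_E}\cE(w)$. After division by $E^k\lambda^{p+1}$, the integrand is $O(|Y|^{\gamma-1-n})$, by \eqref{hY} and \eqref{C2}. It converges to $2^p\Div T_k(D^2\psi+B)\cdot X$. The limit of the flux is $O(r)$. Letting $r\to0$ and using \eqref{up}, we get \eqref{flux}.

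\step7 We complete the proof.

Suppose that $\xi$ is of type (G), with field $X$. Since $\lambda\gtrsim\delta^{1/8}$, Lemma \ref{local} and \eqref{quad} give $\cc(X)\gtrsim|F||XF|\gtrsim\delta^{1.05}$. If $\xi$ is not deep, this contradicts \eqref{shallow}. If $\xi$ is deep, then $\cc(X)\gtrsim\delta$. Write $X$ as a bounded translation plus a field which is bounded in the metric of the bubble. By \eqref{flux} and \eqref{up},
\[
|\cc(X)|\lesssim E^k\lambda^p+\delta^3\lesssim\eps^{0.1k}\delta+\delta^3,
\]
again a contradiction.

So $\xi$ is of type (C). We need the following two lemmas, which are proved in the appendix.

\begin{lemma}\label{chiral}
Let $e_1,e_2,e_3$ be orthonormal covectors on $\RR^m$, and fix a compact set of bubbles. There is a tensor $H_1(z)$, supported in $\{1\le|z|\le2\}$, such that for these bubbles, all $\alpha,\theta$ and all real $s$,
\[
\int\tr S\big([\Pi_\theta(r)]+sH_1\big)^3\,\Div e_1=s^3\,\Gamma ,
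\]
where $\Gamma$ is a positive continuous function of the bubble.
\end{lemma}

\begin{lemma}\label{drift}
There is an $\Omega$-invariant tensor $H_2$, compactly supported off the axis, with the following property. Suppose that $|\Omega(x_\infty)|$ is bounded below, and let $X$ be the unit translation along $\Omega(x_\infty)$. Then $C_*\cF_X<0$ for every $\vartheta_2>0$, provided $\vartheta_0$ is small enough.
\end{lemma}

We use Lemma \ref{chiral} for the bubbles with $y_0=0$, $\frac12\le r_0\le1$ and $\lambda\ge\lambda_*r_0$.

Let $X$ be the unit translation along $\Omega(x_0)$, and $\hat\Omega=\lambda\Omega/|\Omega(x_0)|$. The field $\hat\Omega-\lambda X$ is a rotation about $x_0$, so $\cc(\hat\Omega)=\cc(\lambda X)$. The tensor $h$ is $\Omega$-invariant on a ball of radius $\asymp\varsigma$ about $x_0$, and $\varsigma\gg\lambda/s_1$. So $\cL_{\hat\Omega}\tilde h$ is supported where the cutoff acts, and the quadratic term in Lemma \ref{expand} is $O(\delta^3)$. At scale $\ell(y_0)$, the tensor $h/a(y_0)$ converges to $[\Pi_\theta]+\vartheta_1\chi_3H_1$. The convergence holds in $W^{2,3}$ of the bubble, by Lemma \ref{design}(b). By Lemmas \ref{expand} and \ref{chiral},
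\begin{equation}\label{push}
\cc(\lambda X)=\big(C''\vartheta_1^3\chi_3^3\,\Gamma+o(1)\big)\,a(y_0)^3,\qquad a(y_0)^2\asymp\delta .
\end{equation}

If $\xi$ is not deep, then $\chi_3=1$, and this contradicts \eqref{shallow}. If $\xi$ is deep, \eqref{flux} and Lemma \ref{drift} give
\[
\cc(\lambda X)\le-cE^k\lambda^{p+1}+C\delta^3 .
\]
When $a(y_0)\ge\eps^{0.4k}$ we have $\chi_3=1$, and this contradicts \eqref{push}. When $a=a(y_0)\le\eps^{0.4k}$, the definition of $\ell$ gives
\[
a^3\lambda^{-p-1}\lesssim a^{3-(p+1)/e}+\eps^{0.9k}a^{1-2/p}\lesssim\eps^{1.1k}=o(E^k),
\]
and we again contradict \eqref{push}. Theorem \ref{Main} is proved.\eproof

\appendix
\section{Constructions of special functions and tensors}

\noindent{\bf Proof of Lemma \ref{plug}.} Let $T\subset\RR^m$ be a solid torus $\SSphere^1\times D^{m-1}$ with $0$ in its interior. Choose $L$ with $T\subset{\rm int}(LT)$. The connected cobordism $LT\setminus{\rm int}\,T$ and its boundary components have Euler characteristic zero. So it carries a nonvanishing vector field pointing in along $\partial T$ and out along $\partial(LT)$. By Asimov's theorem \cite{As}, a cobordism of dimension at least $4$ with such a field is built from round handles $\SSphere^1\times D^i\times D^{m-1-i}$.

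Extending periodically, and filling in $T$ as a round $0$-handle, we obtain a function $f_0$ on $\RR^m$ with $f_0(L\hat y)=f_0(\hat y)+2\log L$ outside $T$. Its critical set is a union of circles. Near each of them $f_0={\rm const}-|u|^2+|v|^2$ in product coordinates $\SSphere^1\times\RR^i\times\RR^{m-1-i}$.

In the quotient $\SSphere^{m-1}\times\SSphere^1$ there are finitely many critical circles, and they are null-homotopic. As $m\ge4$, an isotopy takes them to distinct orbits of $\Omega$. We can also match the product coordinates with $\Omega$-equivariant ones. Indeed, the obstruction lies in $\pi_1SO(m-1)$, and $\pi_1(SO(i)\times SO(m-1-i))$ maps onto this group. Lift the isotopy and cut it off near $0$. Treat the finitely many remaining circles in the same way, by a compactly supported isotopy which fixes the others. Let $\phi$ be the resulting function minus $\log(1+|\hat y|^2)$. The bounds follow from periodicity.\eproof

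\noindent{\bf Proof of Lemma \ref{barrier}.} Let $\gamma'=1/(2k)$, and let $K_0$ be the unit disc in the $m$-plane. For $0<\kappa\le1$ put $d_\kappa=({\rm dist}(\cdot,K_0)^2+\kappa^2)^{1/2}$. This function is convex and $1$-Lipschitz, and $N-1$ eigenvalues of its Hessian equal $1/d_\kappa$. So the eigenvalues of $D^2(-d_\kappa^{-\gamma'})$ are at least
\[
\gamma'd_\kappa^{-2-\gamma'}\,(\underbrace{1,\dots,1}_{N-1},0,\dots,0,-1-\gamma').
\]
This vector lies in $\Gamma_k$, because $1+\gamma'<(N-k)/k=1+(p-m)/k$.

Let $\psi_\kappa=-d_\kappa^{-\gamma'}$ for $|Y|\le3$, and $\psi_\kappa=\max\{-d_\kappa^{-\gamma'},-3^\gamma|Y|^{-\gamma}\}$ for $|Y|\ge2$. Then $\psi_\kappa$ is a multiple of $\Phi$ outside a fixed ball. In the sense of smooth lower supports, its Hessian lies in $\bar\Gamma_k$, at distance $\gtrsim d_\kappa^{-2-\gamma'}$ from $\partial\Gamma_k$ on $B_3$.

For $\rho_j=2^j\rho\le1/\lambda$ put $\kappa_j=\eps^{1/2}$ if $\rho_j\le2\rho^{1/2}$, and $\kappa_j=1$ otherwise. Let
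\begin{gather*}
\omega_j=(\rho/\rho_j)^{\gamma/2}+\min\{\rho_j,\rho_j^{-1}\}^{\gamma/2}+(\lambda\rho_j)^{\gamma/2},\\
\Psi=LE\sum_j\omega_j\rho_j^{-\gamma}\psi_{\kappa_j}(Y/\rho_j).
\end{gather*}
Since $\sum\omega_j\asymp1$, the bound in the lemma holds. Also $\Psi=o(1)$, and $|\Psi|\gtrsim E\lambda^\gamma\gg\delta^{2/5}$ on the boundary of the cap.

As $\Gamma_k$ is a convex cone, the margins of the summands add up. By \eqref{hY}, for large $L$ the summand with $\rho_j\asymp\rho+|Y|$ dominates the terms of \eqref{bar} which do not contain $\Psi$. Consider the terms containing $\Psi$. The summands with $\rho_j\gtrsim|Y|$ contribute a small fraction of the total margin. The others contribute at most $C(\eps+\lambda^2|Y|^2)E|Y|^{-2-\gamma}$. For small $s_0$ this is small compared with $\omega_jE|Y|^{-2-\gamma}$, $\rho_j\asymp|Y|$.\eproof

\noindent{\bf Proof of Lemma \ref{chiral}.} Write $\odot$ for the symmetric product. Take
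\[
H=u_1(z)\,e_1\odot e_2+u_2(z)\,e_2\odot e_3+(u_3(z)\cdot dz)\odot e_3 ,
\]
with compactly supported $u_1,u_2,u_3$ and $\Div u_3=0$. We can arrange that
\[
I=\int\Delta u_2\,(\Delta u_3\cdot\nabla u_1)\,dz\ne0,
\]
for example by taking $u_2=\Delta(\Delta u_3\cdot\nabla u_1)\not\equiv0$. Let $H_1=\pm\kappa^{-2}H(\kappa(z-z_1))$, where $|z_1|=\frac32$ and $\kappa$ is large.

Consider the reflections in $e_1,e_2,e_3$ about the center of the bubble. The tensor $[\Pi_\theta]$ is even under all three. The function $\Div e_1=n\omega_1$ is odd under the first and even under the others. So the only terms of $\tr S^3$ which survive integration contain each of the three summands of $H_1$ exactly once. Hence the integral is $s^3\Gamma$, with $\Gamma$ independent of $\Pi_\theta$.

Since $H_1$ is transverse traceless for $\gf$,
\[
S(H_1)_{ij}=-\frac{\Delta(H_1)_{ij}}{2(n-2)}+\frac12\big(\partial_i(H_1)_{jl}+\partial_j(H_1)_{il}-\partial_l(H_1)_{ij}\big)\omega_l+S'_{ij}.
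\]
The two displayed terms are traceless, so the linearized conformal factor solves an equation whose source is of order zero in $H_1$. By the $W^{2,3}$ estimate, $\|S'\|_{L^3}=O(\kappa^{-2-N/3})$.

The product of the three Laplacian terms is traceless. Among the products with one first-order factor, the only one with nonzero trace has that factor coming from $u_1$, through the component $\frac12\partial_iu_1\,\omega_1$ along $dz^i\odot e_2$. Therefore
\[
\Gamma=\pm\kappa^{-1-N}\Big(c_nI\int_{\RR^m}\omega_1^2\,e^{(n-6)\omega}\big|_{z=z_1}dy+O(\kappa^{-1})\Big),\qquad c_n>0,
\]
uniformly on the compact set. We choose the sign and $\kappa$ accordingly.\eproof

\noindent{\bf Proof of Lemma \ref{drift}.} In the second chart take
\[
H_2=\kappa^{-2}\cos(\kappa y_3)\,\zeta\ \eta_1\odot(e_\Omega\pm dr),
\]
where $\zeta(y,r)\not\equiv0$ is an $\Omega$-invariant cutoff supported where $r>0$ and $\Omega\ne0$.

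The Newton tensors of a Hessian are divergence free, so $\Div T_k(D^2\psi+B)$ is linear in $\partial B$. By \eqref{psi}, as $\vartheta_0\to0$ we have $\psi=-M_0\Phi+\vartheta_0\psi_1+o(\vartheta_0)$, where
\[
T^\nu\cdot(D^2\psi_1+B^c+\vartheta_2B_2)=0 .
\]
By the maximum principle, $\psi_1$ is determined by this equation and the bound in \eqref{psi}. So, up to $o(\vartheta_0^2)$, $\cF_X$ is the sum of a linear and a quadratic expression in $B$.

The reflection through $x_\infty$ which reverses $X$ preserves $B^c$. So the terms containing only $B^c$ vanish. The map $z\mapsto J_2z$ preserves $X$ and $B^c$ and reverses $B_2$. So the terms linear in $B_2$ vanish. Moreover, $B_2$ is invariant under the unitary group of $J_1$. Being also odd under $J_2$, it has the form $B_2=\eta_1\otimes{\sf b}+{\sf b}\otimes\eta_1$, where ${\sf b}$ is a combination of $dy$ and $dr$. In particular $T^\nu\cdot B_2=0$, and $B_2$ does not contribute to $\psi_1$.

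Now $X$ is conformal Killing and $\tr T_k=(n-k)\sigma_k$. Integrating by parts,
\[
\cF_X=-\frac{n-k}n\,\vartheta_0^2\vartheta_2^2\int Q\,\Div X\,dY+o(\vartheta_0^2),
\]
where $Q$ is the coefficient of $s^2$ in $\sigma_k(-M_0D^2\Phi+sB_2)$. The eigenvalues of $-M_0D^2\Phi$ are $\varrho(-\mu,1,\dots,1)$ with $\varrho=\gamma M_0|Y|^{-2-\gamma}$. Hence
\[
Q=-\varrho^{k-2}\Big(\Big[\tbinom{n-3}{k-2}-\mu\tbinom{n-3}{k-3}\Big]|{\sf b}|^2+(1+\mu)\tbinom{n-3}{k-3}\,{\sf b}(\nu)^2\Big).
\]
The last coefficient is nonzero because $k\ge3$.

Let $\kappa\to\infty$, and return to the coordinates of the chart. To leading order, ${\sf b}$ is $\cos(\kappa y_3)\,\zeta\,(e_\Omega\pm dr)$ times a function of $|x-x_\infty|$. Let $\varphi$ be the angle from $x_\infty$ to $x$ in the $(y_1,y_2)$-plane. Then $\Div X$ is $\sin\varphi$ times an even function of one sign, and
\[
(e_\Omega\pm dr)(x-x_\infty)=|\Omega(x_\infty)|\sin\varphi\pm r .
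\]
The terms of $Q$ which are even in $\varphi$ integrate to zero. The only odd term is a nonvanishing multiple of $\pm2r|\Omega(x_\infty)|\zeta^2\sin\varphi$, and its product with $\Div X$ has one sign. So for large $\kappa$ the integral is bounded away from zero, uniformly in $x_\infty$ and $M_0$. Its sign is fixed by the choice of $\pm$.\eproof

\end{document}
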